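\documentclass[a4paper,11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\bR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\fe}{\mathfrak{e}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sS}{\mathsf{S}}
\newcommand{\sW}{\mathsf{W}}
\newcommand{\sZ}{\mathsf{Z}}
\newcommand{\om}{\omega}
\newcommand{\nd}{\nabla}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\Pf}{\noindent{\bf Proof:} }
\newcommand{\Endpf}{\quad$\square$\medskip}

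\begin{document}
\title[Q-operators and invariance modulo divergences]{Q-operators and conformal invariance modulo divergences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Branson and Gover proved that their operator $Q_k$ on closed $k$-forms, which is conformally invariant modulo divergences, is not a conformally invariant operator plus a divergence. We show that, in every even dimension $n\ge4$ and for every $k<n/2$, it is the only obstruction to such a decomposition. More generally, we classify the natural $k$-form densities that are conformally invariant modulo divergences and depend polynomially on a metric, a connection and any number of differential forms. The forms may be closed, or arbitrary and bundle-valued. Modulo local invariants and divergences, these densities correspond bijectively to an explicit space of exterior polynomials in the forms, their differentials, the curvature of the connection and the Pontrjagin forms. The closed polynomials are accounted for by $Q_k$. The others yield new nonlinear Q-operators, each with a linear conformal change law.
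\end{abstract}

\maketitle

\section{Introduction}
\subsection{Overview}
A natural density may have conformally invariant integral without being conformally invariant itself. Deser and Schwimmer \cite{DS} conjectured that, modulo local conformal invariants and divergences, the Pfaffian is the only example built from a metric. The conformally flat case was treated in \cite{BGP}, and the conjecture was proved by Alexakis \cite{Al}. A cohomological approach, through the descent equations of anomaly theory, is developed in \cite{Bo,BFL}. In the statement one may replace the Pfaffian by the Q-curvature.

In even dimension $n$, Branson and Gover \cite{BG1} extended the Q-curvature to operators $Q_k$ on closed $k$-forms. In \cite[Section 3]{BG2} they posed the corresponding decomposition problem. Suppose that $1\le k<n/2$ and that a natural operator $S$ on closed $k$-forms is conformally invariant modulo the range of the coderivative $\delta$. Must $S$ have the form $L+\delta U$ with $L$ conformally invariant? Their Theorem 3.2 says that it need not, since $Q_k$ is a counterexample. They also coupled the $Q_k$ to Pontrjagin forms and other closed forms, and so obtained many further Q-like densities and operators. This leaves open how many independent counterexamples there are, and whether the coupled objects are among them.

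We settle both questions. Theorem \ref{linear} shows that every $S$ as above satisfies
$$
S=c\,Q_k+L+\delta U
$$
on closed forms, with a unique constant $c$ and with $L$ conformally invariant on all $k$-forms. This is the linear case of our main result, Theorem \ref{main}, in which $S$ may depend polynomially on a connection and on any collection of closed forms and arbitrary bundle-valued forms. There we attach to $S$ an exterior polynomial $\sigma(S)$ of degree $k$, prove that it vanishes exactly when $S=L+\delta U$, and determine which polynomials occur.

If all the forms are closed, then every obstruction is $Q_k$ applied to such a polynomial. In general, however, $\sigma(S)$ need not be closed, and we obtain Q-operators beyond those of \cite{BG1,BG2}; a formula for one is given in Section \ref{example}. For $k=0$ we find that forms and connections add no obstruction to the Pfaffian. In particular, for $k\ge1$ the pairing defined by $Q_k$ is the integral of a conformally invariant bidifferential operator (Corollary \ref{bidiff}). The case of a metric alone with $k=0$ is Alexakis's theorem, which our proof does not use.

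Like \cite{Bo,BFL}, we use descent equations and eliminate the derivatives of the Schouten tensor. What must then be proved is a vanishing theorem for the cohomology of the conformal variation. In Section \ref{vanish} we use a contravariant form to convert this into a statement about divergences, which follows from Kostant's theorem. The contravariant form degenerates when one of the differential forms has large degree. We deal with this in Section \ref{proof} by exchanging that form with the test form, a step that needs the Q-operators for non-closed forms.

\subsection{Basic constructions}
Throughout, $n=2m\ge4$. Metrics have a fixed but arbitrary signature, and $O(n)$ is the corresponding orthogonal group. As in \cite{BG2}, $\cE^k$ denotes the $k$-forms, $\cC^k$ the closed $k$-forms, and $\cE_k$ the $k$-forms of conformal weight $2k-n$. The pairing $\langle\xi,S\rangle=\int\xi\cdot S$ of $\cE^k$ with $\cE_k$ is conformally invariant, and so is the formal adjoint $\delta:\cE_{k+1}\to\cE_k$ of $d$. A hat indicates evaluation at $\widehat g=e^{2\om}g$.

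Fix a compact Lie group $K$, possibly trivial, with Lie algebra $\fk$. Our {\em data} consist of a metric $g$ with curvature $R$, a connection $D$ with curvature $F$ on a principal $K$-bundle, and finitely many forms $u_\alpha$ of prescribed degrees $l_\alpha\ge0$. Each $u_\alpha$ is declared to be either {\em closed}, meaning an ordinary closed form, or {\em free}, meaning an arbitrary form with values in the bundle associated to a given representation of $K$. Conformal changes affect only $g$; we do not consider arguments of nonzero conformal weight.

A {\em natural} tensor is an $O(n)\times K$-equivariant polynomial in $R$, $F$, the $u_\alpha$ and their covariant derivatives. Formulas that agree on all data are identified. The {\em order} of a monomial is found by counting $1$ for each $\nd$, $2$ for each $R$ or $F$, and $l_\alpha$ for each $u_\alpha$. Let $\cN_k$ be the space of natural $k$-forms of order $n-k$. We view these as sections of $\cE_k$, and write $\cI_k\subset\cN_k$ for the conformally invariant ones.
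\medskip

\noindent{\bf Definition:} An element $S\in\cN_k$ is {\em globally invariant} if $\langle\xi,S\rangle$ is conformally invariant for all data on compact manifolds and all $\xi\in\cC^k$. These elements form a space $\cG_k$.
\medskip

Clearly $\cI_k+\delta\cN_{k+1}\subset\cG_k$, and our aim is to compute the quotient. The hypothesis of \cite{BG2}, invariance modulo the range of $\delta$, implies global invariance. Every finite jet of the data occurs on a torus, so local identities may be tested on compact manifolds. For example, if $k\ge1$ and $S\in\cG_k$, then taking $\xi$ exact shows that $\delta S\in\cI_{k-1}$.

All these spaces, and all the maps below, are graded by {\em multidegree}, that is, by the degrees of homogeneity $\mu_\alpha$ in the $u_\alpha$. We say that $u_\alpha$ {\em occurs} if $\mu_\alpha>0$.

\section{Exterior polynomials and the $Q_k$ operators}
Let $\cA=\bigoplus\cA^j$ be the algebra of natural forms generated by the Pontrjagin forms of $g$ and the $K$-invariant exterior polynomials in $F$, $u_\alpha$ and $d^Du_\alpha$. Its elements are conformally invariant, because the Pontrjagin forms are (see \cite[Section 2]{BG2}). The next lemma is a version of Gilkey's theorem, and the proof follows \cite{ABP}.

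\begin{lemma}\label{gilkey}
A nonzero natural $j$-form has order at least $j$, and those of order $j$ make up $\cA^j$. Hence $\cN_i=0$ for $i>m$, and $\cN_m=\cI_m=\cA^m$. The same holds for forms with values in an associated bundle, with equivariant polynomials in place of invariant ones.
\end{lemma}

\Pf By Weyl's theorem it is enough to consider a partial contraction of factors $\nd^pR$, $\nd^pF$, $\nd^pu_\alpha$, skewed over its $j$ free indices. By the first Bianchi identity, at most two of the four indices of any $R$ can be free. Thus $j$ is at most the order. In the case of equality, all indices are free except two on each $R$, and the same identity lets us take these to be the last pair. The derivatives are then exterior covariant derivatives. These annihilate $R$ and $F$, while $d^Dd^Du=F\wedge u$. The contracted indices form traces of powers of the curvature $2$-form. \Endpf

We recall the following from \cite{BG1} and \cite[Proposition 3.1]{BG2}. For $0\le k\le m$ there are natural operators $Q_k:\cE^k\to\cE_k$, with leading term a nonzero multiple of $(d\delta)^{m-k}$, such that
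\begin{equation}\label{Qlaw}
\widehat Q_ku=Q_ku+\delta Q_{k+1}(d\om\wedge u),\qquad u\in\cC^k,\quad k<m .
\end{equation}
We scale the whole family so that $Q_m=1$. Then $Q_01$ is a nonzero multiple of the Q-curvature.
\medskip

\noindent{\bf Definition:} An element $\chi\in\cA^k$ is {\em admissible} if it is independent of every free form of degree exactly $k$ and, when $k=1$, also of the connection $D$.

\begin{theorem}\label{main}
For any choice of data and any $k\in\{0,\dots,n/2-1\}$ there is a linear map $\sigma:\cG_k\to\cA^k$ with the following properties.
\begin{itemize}
\item[(i)] If $\chi\in\cA^k$ is closed, then $\sigma(Q_k\chi)=\chi$.
\item[(ii)] The kernel of $\sigma$ is $\cI_k+\delta\cN_{k+1}$.
\item[(iii)] The range of $\sigma$ is the space of admissible elements.
\item[(iv)] Each admissible $\chi$ is the image of an element $Q^\chi\in\cG_k$ that satisfies
$$
\widehat Q^\chi=Q^\chi+\delta T(d\om),
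$$
where $T$ is natural and linear in $d\om$, and $\delta T$ is conformally invariant.
\end{itemize}
In particular, if all the $u_\alpha$ are closed, then
$$
\cG_k=Q_k\cA^k\oplus(\cI_k+\delta\cN_{k+1}),
$$
and $Q_k$ is injective on $\cA^k$.
\end{theorem}

The proof occupies the next three sections.
\medskip

\noindent{\bf Remark:} By Lemma \ref{gilkey} there is nothing to classify when $k\ge n/2$. If a volume form is allowed in natural formulas, the additional terms are Hodge duals of elements of $\cA^{n-k}$, and so are conformally invariant. In odd dimensions only such terms exist, since the number of indices of a monomial has the parity of its order.

\section{Natural divergences and the map $\sigma$}
\subsection{Leading terms}
Let $g_0$ be the flat metric on $\bR^n$, let $\Lambda^i$ be the $i$th exterior power of $\bR^n$, identified with its dual, and let $\sS=\bR[\partial_1,\dots,\partial_n]$. A {\em linear expression} in a tensor field on $\bR^n$ is a finite linear combination of its partial derivatives at the origin. For an unconstrained field these form a free $\sS$-module. We need three other kinds of module:
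\begin{itemize}
\item $\sZ_l$, the linear expressions in a closed $l$-form (so $\sZ_0=\bR$);
\item $\sR$, the linear expressions in a symmetric tensor $h_{ab}$ that vanish whenever $h_{ab}=\partial_{(a}Y_{b)}$;
\item $\sW\subset\sR$, those that also vanish whenever $h=2\om g_0$.
\end{itemize}
They are graded by order, with $h$ of order $0$. Let $\fe$ and $\fg$ be the Lie algebras of Killing and conformal Killing fields of $g_0$. Transposing the de Rham complex and the two Killing operators on polynomial fields gives exact sequences
\begin{gather*}
0\to\sZ_l\to\sS\otimes\Lambda^{l-1}\to\dots\to\sS\otimes\Lambda^0\to\bR\to0,\\
0\to\sR\to\sS\otimes S^2\to\sS\otimes\Lambda^1\to\fe^*\to0,\\
0\to\sW\to\sS\otimes S^2_0\to\sS\otimes\Lambda^1\to\fg^*\to0,
\end{gather*}
where $S^2$ and $S^2_0$ denote the symmetric and the trace-free symmetric tensors.

For an $\sS$-module $\sM$, write $H_i(\sM)$ for the homology of the Koszul complex $\Lambda^i\otimes\sM$, whose differential is contraction with $\partial$. We give $\Lambda^i$ order $i$. On tensor products $\partial$ acts by the Leibniz rule.

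\begin{lemma}\label{shift}
Let $\sZ=\sZ_{l_1}\otimes\dots\otimes\sZ_{l_p}$ and $\rho=2r+l_1+\dots+l_p$. For $i\ge1$ there are isomorphisms of graded $O(n)$-modules
$$
H_i(\sR^{\otimes r}\otimes\sZ)\cong H_{i+\rho}((\fe^*)^{\otimes r}),\qquad
H_i(\sW^{\otimes r}\otimes\sZ)\cong H_{i+\rho}((\fg^*)^{\otimes r}).
$$
\end{lemma}

\Pf The tensor product of a free module with any module $\sM$ is free, and so has no homology in positive degrees. Tensoring the first sequence with $\sM$ therefore gives $H_i(\sZ_l\otimes\sM)\cong H_{i+l}(\sM)$ for $i\ge1$. In the same way $\sR$ may be replaced by $\fe^*$, and $\sW$ by $\fg^*$, at the cost of a shift by $2$. Treat the factors one at a time. \Endpf

Let $\cJ$ be the algebra of polynomials in the components of $R$, $F$, the $u_\alpha$ and their covariant derivatives, taken in an orthonormal frame at a point. Thus $\cN_i$ is the part of $(\Lambda^i\otimes\cJ)^{O(n)\times K}$ of order $n$. Equivalently (see \cite{ABP}), $\cJ$ consists of the polynomials in the Taylor coefficients of $g-g_0$, the connection form $A$ and the $u_\alpha$, in normal coordinates and radial gauge. The only constraints on these coefficients are linear:
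$$
(g-g_0)_{ab}x^b=0,\qquad A_ax^a=0,\qquad du_\alpha=0\ \text{ if $u_\alpha$ is closed}.
$$
The first two define complements to the tensors $\partial_{(a}Y_{b)}$ and to the exact $1$-forms. So $\cJ$ is freely generated by $\sR$, by $\sZ_2\otimes\fk^*$, by a copy of $\sZ_l$ for each closed $l$-form, and by a copy of $\sS\otimes\Lambda^l$ for each component of a free $l$-form. In this last module the expressions in $du$ form a submodule $\sZ_{l+1}$, with quotient $\sZ_l$.

We give $\sR$ {\em level} $2$ and each $\sZ_l$ level $l$, and let levels add in products. This defines a decreasing filtration of $\cJ$, which is finite in each order. The associated graded algebra $\gr\cJ$ is the symmetric algebra on $\sR$ and copies of the $\sZ_l$. On a generator, the derivation $\nd_a$ differs from $\partial_a$ by terms with an additional curvature factor, and these have higher level. Hence $\nd_a$ induces $\partial_a$ on $\gr\cJ$.

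Part (i) below is a form of the covariant Poincar\'e lemma; compare \cite{BDK}.

\begin{proposition}\label{exact}
Let $T\in\cN_i$. Then $T\in\delta\cN_{i+1}$ in each of the following cases.
\begin{itemize}
\item[(i)] $i\ge1$ and $\delta T=0$.
\item[(ii)] $\langle\xi,T\rangle=0$ for all closed $\xi$ on compact manifolds, and $T$ is linear in one of the forms, of positive degree.
\end{itemize}
\end{proposition}

\Pf (i) Up to nonzero factors, $\delta$ induces the Koszul differential on $\Lambda\otimes\gr\cJ$. Taking invariants is exact, so it suffices to show that $H_i(\gr\cJ)$ has no $O(n)$-invariants. Now $\gr\cJ$ is a sum of direct summands of modules $\sR^{\otimes r}\otimes\sZ$. By Lemma \ref{shift}, their homology is a subquotient of $\Lambda^{i+\rho}\otimes(\Lambda^1\oplus\Lambda^2)^{\otimes r}$. Since $i+\rho>2r$, every complete contraction on this space pairs two skew indices, and so vanishes.

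(ii) If $i\ge1$, then $\delta T=0$ and (i) applies. If $i=0$, call the form $v$ and integrate by parts to get $T=v\cdot Y+\delta U$, with $Y$ independent of $v$. For free $v$ the hypothesis gives $Y=0$. For closed $v$ it gives $\delta Y=0$, so $Y=\delta Y'$ by (i), and $v\cdot\delta Y'$ is a natural divergence because $dv=0$. \Endpf

\subsection{Descent}
Adjoin to the data closed $1$-forms, written $d\om_1,\dots,d\om_j$. Let $\cD^{i,j}$ consist of the elements of the resulting space $\cN_i$ that are multilinear and alternating in these. Define $s:\cD^{i,j}\to\cD^{i,j+1}$ by
$$
(sT)(\om_0,\dots,\om_j)=\sum_{p=0}^j(-1)^p\frac{d}{dt}\Big|_{t=0}
T^{\exp(2t\om_p)g}(\om_0,\dots,\om_{p-1},\om_{p+1},\dots,\om_j).
$$
The right side depends only on the $d\om_p$, as constant rescalings act trivially on $\cN_i$. We have $s^2=0$ and $s\delta=\delta s$. Integration along the path $e^{2t\om}g$ shows that $\cI_i$ is the kernel of $s$ on $\cD^{i,0}=\cN_i$. By Proposition \ref{exact}(i) and alternation, $\delta$ is exact at $\cD^{i,j}$ for $i\ge1$. Put $\Omega_j=j!\,d\om_1\wedge\dots\wedge d\om_j$. Lemma \ref{gilkey} gives
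\begin{equation}\label{top}
\cD^{m,j}=\Omega_j\wedge\cA^{m-j},\qquad s\cD^{m,j}=0,\qquad \cD^{m+1,j}=0 .
\end{equation}

A {\em descent} of $S\in\cN_k$ is a sequence $S_q\in\cD^{k+q,q}$, $0\le q\le m-k$, with
$$
S_0=S,\qquad sS_q=\delta S_{q+1}.
$$
By \eqref{top}, its last term is $\Omega_{m-k}\wedge\chi$ for a unique $\chi\in\cA^k$.

\begin{proposition}\label{sigma}
Let $k\le m$. An element $S\in\cN_k$ has a descent if and only if it is globally invariant. The form $\sigma(S):=\chi$ does not depend on the descent. If $k<m$, then $\sigma$ vanishes on $\cI_k+\delta\cN_{k+1}$, and $\sigma(Q_k\chi)=\chi$ for closed $\chi\in\cA^k$.
\end{proposition}

\Pf For $k=m$ the map $\sigma$ is the identity, so let $k<m$. If $sS=\delta S_1$, then $S\in\cG_k$. Conversely, if $S\in\cG_k$, then Proposition \ref{exact}(ii) applies to $sS$ and provides $S_1$. Given $S_q$ with $q\ge1$, we have $\delta sS_q=s^2S_{q-1}=0$, and exactness provides $S_{q+1}$.

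Now take any descent of $S=L+\delta U_0$, where $L\in\cI_k$. Exactness gives inductively $S_q=sU_{q-1}+\delta U_q$, with $U_q\in\cD^{k+q+1,q}$. For $q=m-k$ both terms vanish by \eqref{top}. The case $S=0$ shows that $\sigma$ is well defined. Finally, for closed $\chi$, \eqref{Qlaw} says that $S_q=Q_{k+q}(\Omega_q\wedge\chi)$ is a descent. \Endpf

We shall also use {\em linearisations}. Start from the trivial connection on the trivial bundle, give the $0$-forms constant values, and set the other $u_\alpha$ to zero. Let $a$ be an arbitrary scalar-valued form. Add $t\,a\otimes X$ either to the connection or to one free form, where $a$ has the appropriate degree and $X$ is a fixed vector in $\fk$ or in the relevant representation. The metric and the $d\om_p$ remain arbitrary. Differentiating at $t=0$ turns a natural $T$ into a natural $\lambda T$, linear in the free form $a$. Each such map $\lambda$ commutes with $s$ and $\delta$, and hence with $\sigma$.

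\section{A vanishing theorem}\label{vanish}
\subsection{The flat model}
The algebra $\fg$ acts on $\sW$ and on the $\sZ_l$. Up to signs, the translations act by $\partial_a$ and the dilation by the order. The quadratic fields act by commuting operators $\kappa^a$ that lower the order by one. A vector killed by all $\kappa^a$ is called {\em singular}. We use two known results.

The first is the classification of $\fg$-invariant linear differential operators between irreducible weighted tensor bundles on $\bR^n$, $n\ge4$ even (\cite{BC}; see \cite{ES} and \cite[Section 2]{GP}). It implies the following.
\begin{itemize}
\item[(C)] A nonzero invariant operator on $\cE^p$ has differential order $0$, $1$ or, if $p<m$, $n-2p$. On trace-free perturbations of the metric it has differential order $0$, $2$ or $n$.
\end{itemize}
Singular linear expressions are exactly the components of invariant operators. So the singular vectors of $\sZ_l\subset\sS\otimes\Lambda^{l-1}$, $l\ge1$, have order $l$ or $n-l+1$, and those of $\sW$ have order $2$ or $n$.

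The second is a consequence of Kostant's theorem \cite{Ko}.
\begin{itemize}
\item[(K)] Let $E$ be a finite-dimensional $\fg$-module with $E^{\fg}=0$. As modules for the subalgebra of rotations and dilations, $H_*(E)$ and $H_*(\bR)=\bigoplus_p\Lambda^p$ have no irreducible component in common.
\end{itemize}

The module $\sR$ is spanned by the derivatives of the linearised curvature. As $n\ge4$, the Cotton tensor is a multiple of the divergence of the Weyl tensor. Thus the derivatives of the Weyl tensor and the symmetrised derivatives of the Schouten tensor already span $\sR$. On $h=2\om g_0$ the former vanish, while the latter give minus the derivatives of $\om$ of order at least $2$. Hence $\sW$ is generated by its lowest-order part, and evaluation on $2\om g_0$ gives an isomorphism
\begin{equation}\label{schouten}
\sR/\sW\cong\operatorname{span}\{\om_I:|I|\ge2\},
\end{equation}
where $\om_I$ is the derivative at the origin with multi-index $I$. Each $\sZ_l$ is also generated by its lowest-order part.

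It follows that each of $\sW$ and $\sZ_l$ carries a {\em contravariant form} (see \cite[Chapter 3]{Hu}). This is a symmetric $O(n)$-invariant bilinear form that extends the metric on the lowest-order part, makes different orders orthogonal, and satisfies $(\partial_ax,y)=(x,\kappa_ay)$. Its radical is a submodule missing the lowest-order part, and the vectors of least order in the radical are singular. By (C), the form is therefore nondegenerate on $\sW$ in orders at most $n-1$, and on $\sZ_l$ in orders at most $n-l$.

Write $H^j(\sM)$ for the cohomology of $\Lambda^j\otimes\sM$ under $\om_a\kappa^a$, where $\om_1,\dots,\om_n$ now denote the generators of the exterior algebra.

\begin{lemma}\label{flat}
Let $\sM=\sW^{\otimes r}\otimes\sZ_{l_1}\otimes\dots\otimes\sZ_{l_p}$ and $\rho=2r+\sum l_\beta$. Suppose that $1\le i<m$, $j\ge1$, and $2l_\beta-\rho<i+j$ for every $\beta$. Then the $O(n)$-module $\Lambda^i$ does not occur in the part of $H^j(\sM)$ of order $n-i$.
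\end{lemma}

\Pf The three terms of the complex that compute this part involve $\sM$ only in orders at most $n-i-j+1$. We may assume $\rho\le n$, as otherwise they are zero. In these terms a factor $\sW$ has order at most $n-1$, and a factor $\sZ_l$ has order at most
$$
n-i-j+1-(\rho-l)\le n-l .
$$
So the tensor product of the contravariant forms is nondegenerate on all three. Both $\partial_a$ and $\kappa_a$ act by the Leibniz rule, so they remain adjoint on $\sM$. Thus the adjoint of $\om_a\kappa^a$ is the Koszul differential. In order $n-i$, it follows that $H^j(\sM)$ is dual to $H_j(\sM)$. By Lemma \ref{shift} the latter is $H_{j+\rho}(E)$, where $E=(\fg^*)^{\otimes r}$.

For the Lie algebra of rotations and dilations, a copy of $\Lambda^i$ placed in order $n-i$ is isomorphic to $\Lambda^{n-i}=H_{n-i}(\bR)$. By (K), it can only lie in $H_{j+\rho}(E^\fg)=\Lambda^{j+\rho}\otimes E^\fg$, and comparing orders gives $j+\rho=n-i$. Now $\fg\cong\Lambda^2\bR^{n+2}$ and $2r<n+2$. Hence $E^\fg$ is spanned by metric contractions, and the full group $O(n)$ acts trivially on it. But $\Lambda^{n-i}$ and $\Lambda^i$ are inequivalent irreducible $O(n)$-modules, since $i\ne m$. \Endpf

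\subsection{The curved case}
At a point $x$, we may compute $s$ using functions $\om$ with $\om(x)=0$. The corresponding rescalings preserve orthonormal frames at $x$. Let $\om_I$, $|I|\ge1$, be the derivatives of $\om$ at $x$ in normal coordinates, and let $\cB$ be the tensor product of $\cJ$ with the exterior algebra on the $\om_I$. Then $s$ is an odd derivation of $\cB$ that preserves order, and $\cD^{i,*}$ is the space of $O(n)\times K$-maps from $\Lambda^i$ to the part of $\cB$ of order $n-i$. In $\cB$ we give the first derivatives $\om_a$ level $0$, and all other $\om_I$ level $2$. Let $\cJ'\subset\gr\cJ$ be the subalgebra obtained by replacing $\sR$ with $\sW$.

\begin{lemma}\label{reduce}
The differential $s$ does not lower the level. The algebra $\Lambda(\om_a)\otimes\cJ'$ is a subcomplex of $\gr\cB$, with differential $\om_a\kappa^a$, and its inclusion induces an isomorphism on cohomology.
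\end{lemma}

\Pf We examine the generators. First, $s\om_a=0$. Also $s\om_{ab}=0$, because it is a combination of products $\om_c\om_d$ and there is no nonzero equivariant map $S^2\to\Lambda^2$. For $|I|\ge3$, counting orders shows that every term of $s\om_I$ has a factor of level $2$. A term of level exactly $2$ must contain some $\om_a$.

For $X\in\sR$ we have
$$
sX=X(2\om g_0)+\om_aX^a+(\text{terms with at least two factors of level $2$}),
$$
with $X^a\in\sR$. For any other generator $X$ of $\cJ$ we have $sX=\om_aX^a$ plus terms with an additional factor of level $2$, where $X^a$ is a linear expression in the same field as $X$.

To identify $X^a$, let $\om$ be a linear function on $\bR^n$ and let $Y$ be the quadratic field with $\mathcal{L}_Yg_0=2\om g_0$. The flow of $Y$ fixes the origin and the frames there, so pulling back all the data by it does not change the value of $X$. For $X\in\sW$, apply this at $g=g_0+th$. All factors of level $2$ are then $O(t)$, and the coefficient of $t$ gives
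$$
\om_aX^a(h)=-X(\mathcal{L}_Yh-2\om h).
$$
For a form $u$, or a perturbation $u$ of the trivial connection, the same argument at $g_0$ gives $\om_aX^a(u)=-X(\mathcal{L}_Yu)$. In each case this says $X^a=\kappa^aX$. In particular the submodule $\sZ_{l+1}$ belonging to a free $l$-form is preserved. This proves all but the last assertion.

Finally, filter $\gr\cB$ by the number of factors $\om_a$. The part of $s$ that preserves this number is the derivation that sends $X\in\sR$ to $X(2\om g_0)$ and kills the other generators. By \eqref{schouten}, a complement of $\sW$ in $\sR$ and the $\om_I$ with $|I|\ge2$ generate a tensor factor with cohomology $\bR$. So the inclusion is an isomorphism on cohomology for this part of $s$. The filtration is finite, and the same therefore holds for $s$. \Endpf

Fix a multidegree, and put $N=\sum\mu_\alpha l_\alpha$. Define the {\em excess} of a form of degree $l$ that occurs to be
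$$
2l-N\ \text{ if it is closed},\qquad 2l+1-N\ \text{ if it is free}.
$$
These numbers are at most $l$ and $l+1$ respectively. Let $e$ be the largest excess, with $e=0$ if no form occurs. The forms $d\om_p$ are not counted in $N$ or $e$.

\begin{theorem}\label{vanishing}
Suppose that $1\le i<m$, $j\ge1$ and $i+j>e$. Let $T\in\cD^{i,j}$ have the given multidegree and satisfy $sT=0$.
\begin{itemize}
\item[(i)] Unless $i=j=1$ and $N=0$, we have $T\in s\cD^{i,j-1}$. This also holds if $T$ takes values in an associated bundle.
\item[(ii)] If $i=j=1$ and $N=0$, then $T\in s\cD^{1,0}$ provided that $\lambda T$ is $s$-exact for every linearisation $\lambda$ in the connection.
\end{itemize}
\end{theorem}

\Pf In this multidegree, $\cJ'$ is a sum of direct summands of modules $\sM$ as in Lemma \ref{flat}, where $\rho$ is the level. We always have $\rho\ge N$, and $\rho\ge N+1$ if the differential of a free form contributes a factor. So a factor $\sZ_l$ that comes from one of the forms satisfies $2l-\rho\le e$. A factor $\sZ_2$ that comes from the connection satisfies $4-\rho\le2-N$. In case (i), Lemma \ref{flat} therefore applies to every $\sM$. By Lemma \ref{reduce}, the leading term of $T$ is a coboundary in $\gr\cB$. Subtracting a coboundary from $T$ then raises its level, and after finitely many steps nothing remains. The two lemmas hold before $K$-invariants are taken, so bundle values make no difference.

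In case (ii), Lemma \ref{flat} covers all summands except those of level $2$ that consist of one connection factor multiplied by undifferentiated $0$-forms. After subtracting coboundaries we may assume that $T$ has level at least $2$, and that its level $2$ part $T_2$ lies in the complex of these summands. It remains to show that $T_2$ is a coboundary.

The map $\lambda$ does not lower levels. The level $2$ part of $\lambda T$ is $T_2$, evaluated at the constants and the vector $X\in\fk$ that define $\lambda$, and regarded as an expression in $da$. Write $\lambda T=sY$. The level $1$ part of $Y$ consists of singular vectors of $\sZ_1$ of order $n-1$, so it vanishes by (C). The level $2$ part of $Y$ then shows that this evaluation of $T_2$ is a coboundary in the complex of $\sZ_2$. As this holds for all constants and all $X$, the class of $T_2$ is zero. \Endpf

\section{The classification}\label{proof}
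We now prove Theorem \ref{main}, working in a fixed multidegree. Proposition \ref{sigma} gives part (i) and one inclusion in part (ii). Call the elements of $\cI_k+\delta\cN_{k+1}$ {\em trivial}.

\subsection{Small excess}\label{small}
Suppose that $e\le k+1$, and that $k$ and $N$ are not both zero. We claim that $\sigma(S)=0$ implies that $S$ is trivial.

Take a descent of $S$, so that $S_{m-k}=0$. If $S_{q+1}=0$ with $q\ge1$, then $S_q\in\cD^{k+q,q}$ is a cocycle. Since $k+2q>e$, Theorem \ref{vanishing}(i) gives $S_q=sU$. Replace $S_{q-1}$ by $S_{q-1}-\delta U$ and $S_q$ by $0$; the descent equations still hold. Repeating this, we reach $S_1=0$ after changing $S$ by at most a divergence. The new $S$ is conformally invariant, as claimed.

The argument also covers the case in which $k=0$, no form occurs, and $\fk$ has no nonzero $K$-invariant vector. Indeed, $\lambda T$ is then a $K$-invariant linear function of $X\in\fk$. It vanishes, and so Theorem \ref{vanishing}(ii) supplies the last step.

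\subsection{Construction of the Q-operators}\label{construct}
We prove part (iv). If $k=0$, an admissible $\chi$ is a polynomial in closed $0$-forms, and we take $Q^\chi=Q_0\chi$. For $k\ge1$ we use downward induction on $k$, for all data at once.

Let $\chi\ne0$ be admissible. Then $N\le k$ and no free form of degree $k$ occurs, so $e\le k$. Adjoin a closed $1$-form $\theta$. The element $\theta\wedge\chi\in\cA^{k+1}$ is admissible. So there is $T(\theta)\in\cG_{k+1}$, linear in $\theta$, with $\sigma(T)=\theta\wedge\chi$. This is the inductive hypothesis if $k+1<m$, and for $k+1=m$ we take $T=\theta\wedge\chi$. Since $\delta T$ is conformally invariant, $\delta T(d\om)\in\cD^{k,1}$ is a cocycle. We claim that
\begin{equation}\label{solve}
\delta T(d\om)=sQ^\chi\qquad\text{for some }Q^\chi\in\cN_k .
\end{equation}

This follows from Theorem \ref{vanishing}(i) unless $k=1$ and $N=0$. In that case let $\lambda$ be a linearisation in the connection, with $\theta=d\om$ left arbitrary. By admissibility, $\sigma(\lambda T)=\theta\wedge\lambda\chi=0$. If $m=2$, this says that $\lambda T=0$. If $m>2$, Section \ref{small}, applied to the forms $\theta$ and $a$, gives $\lambda T=L+\delta U$ with $L$ invariant. Now $L(d\om)\in\cD^{2,1}$ is a cocycle, linear in the free $1$-form $a$, which has excess $2$. It is exact by Theorem \ref{vanishing}(i), and hence so is $\lambda\delta T=\delta L$. Thus Theorem \ref{vanishing}(ii) gives \eqref{solve}.

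Integrating \eqref{solve} along $e^{2t\om}g$ gives the stated change law. To compute $\sigma(Q^\chi)$, take a descent $(T_q)$ of $T$ and put
$$
S_{q+1}=\frac1{q!}\sum_{\pi}\operatorname{sgn}(\pi)\,
T_q(\om_{\pi(1)},\dots,\om_{\pi(q)})\big|_{\theta=d\om_{\pi(q+1)}},
$$
where $\pi$ runs over the permutations of $q+1$ letters. This operation commutes with $s$ and $\delta$, and it takes $\Omega_q\wedge\theta$ to $\Omega_{q+1}$. So, with $S_0=Q^\chi$, we have a descent ending in $\Omega_{m-k}\wedge\chi$.

\subsection{Large excess}
Suppose that $S\in\cG_k$ and that some form $v$, of degree $l$, has excess at least $k+2$. We show that $S$ is trivial. A form with $\mu_\alpha\ge2$ has excess at most $1$, so $S$ is linear in $v$. If $N'=N-l$, then $l\ge k+1+N'$, and the inequality is strict when $v$ is closed.

Integration by parts gives
$$
\langle\xi,S(v)\rangle=\langle v,S^*(\xi)\rangle,\qquad \xi\in\cC^k .
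$$
Here $S^*\in\cN_l$ refers to the data with $v$ replaced by $\xi$, and it takes values in the dual bundle if $v$ is bundle-valued. For the new data all excesses are at most $l$. This stays true if $\xi$ is made free, or is replaced by a closed $(k+1)$-form. We shall find $T\in\cN_l$, linear in a {\em free} scalar-valued $k$-form $\xi$, with the following property:
\begin{equation}\label{extend}
\begin{gathered}
\langle v,T(\xi)\rangle\text{ is conformally invariant,}\\
\text{and equals }\langle\xi,S(v)\rangle\text{ when }d\xi=0 .
\end{gathered}
\end{equation}
Given $T$, its formal adjoint $L(v)$ lies in $\cI_k$, and $S-L$ is a divergence by Proposition \ref{exact}(ii).

If $l\ge m$, any extension of $S^*$ to free $\xi$ will do, by Lemma \ref{gilkey}. So let $l<m$. We first show that every $L_0\in\cI_l$ of the multidegree of $S^*$ has a conformally invariant extension to free $\xi$. Let $L_1$ be any natural extension. The cocycle $sL_1$ vanishes on closed $\xi$. In normal coordinates it therefore involves only the submodule $\sZ_{k+1}$ of the expressions in $\xi$, so it is a natural expression in the closed form $d\xi$. Theorem \ref{vanishing}(i), with $(i,j)=(l,1)$, gives $sL_1=sL_2$ with $L_2$ a natural expression in $d\xi$. Then $L_1-L_2$ is the required extension.

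If $v$ is free, then $S^*$ is conformally invariant, and we take $T$ to be such an extension of it. If $v$ is closed, then $S^*\in\cG_l$, and $\sigma(S^*)=\xi\wedge\chi$ with $\chi\in\cA^{l-k}$ independent of $\xi$. Now $l\ge2$, and all the forms that occur in $S^*$ have degree less than $l$. Hence $\xi\wedge\chi$ is admissible even when $\xi$ is free, and Section \ref{construct} provides $Q^{\xi\wedge\chi}$ for free $\xi$. By Section \ref{small}, for closed $\xi$ we have
$$
S^*=Q^{\xi\wedge\chi}+L_0+\delta U,\qquad L_0\in\cI_l .
$$
The sum of $Q^{\xi\wedge\chi}$ and an invariant extension of $L_0$ satisfies \eqref{extend}.

\subsection{The case $k=N=0$}\label{zero}
Let $S\in\cG_0$ with $\sigma(S)=0$. Suppose that a free form $u$ occurs, with homogeneity $\mu$. The Euler--Lagrange expression $Y$ of $\int S$ with respect to $u$ is conformally invariant, and $\mu S=u\cdot Y+\delta U$. So $S$ is trivial.

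Otherwise only closed $0$-forms occur. They are locally constant and factor out, leaving a function of $g$ and $D$. Write $\fk=\fk^K\oplus\fk'$, where $\fk^K$ is the Lie algebra of the centre of $K$. The jets of $F$ are the same as those of independent data consisting of closed $2$-forms (the components along $\fk^K$) and the curvature of a connection for the quotient of $K$ by its centre. This change of data alters neither $\cD^{i,j}$ nor $\sigma$. In each new multidegree, either $N>0$, or no form occurs and $\fk'$ has no invariant vector. Both cases have been treated, so part (ii) is proved.

\subsection{Admissibility}
It remains to show that $\sigma(S)$ is always admissible. For $k\ge1$, an element of $\cA^k$ can depend on a free $k$-form only through a linear term whose coefficients are polynomials in the $0$-forms. For $k=1$ the same is true of its dependence on the connection form. For $k=0$ it is a polynomial in the $0$-forms. So if $\sigma(S)$ is not admissible, some linearisation produces a globally invariant linear operator $P:\cE^k\to\cE_k$ with $\sigma(Pa)=ca$ and $c\ne0$.

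For $k=0$ this is impossible, since the first argument of Section \ref{zero} shows that $Pa$ is trivial. For $k\ge1$ we argue as in \cite[Theorem 3.2]{BG2}. Parts (i) and (ii) give $P=cQ_k+L+\delta U$ on $\cC^k$, with $L$ invariant there. The operators $\delta P$ on $\cE^k$ and $Ld$ on $\cE^{k-1}$ are conformally invariant. On flat space they are homogeneous of differential order $n-2k+1$, so they vanish by (C). Hence $c\,\delta Q_kd=0$ on flat space, which contradicts the form of the leading term of $Q_k$. This completes the proof of Theorem \ref{main}. \Endpf

\section{Operators on closed forms and the linear Q-space}
We can now give the full answer to the question of \cite[Section 3]{BG2}.

\begin{theorem}\label{linear}
Let $0\le k<n/2$, and let $S:\cE^k\to\cE_k$ be a natural linear differential operator built from the metric. Suppose that $\langle\xi,S\eta\rangle$ is conformally invariant for all $\xi,\eta\in\cC^k$ on compact manifolds. Then
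$$
S|_{\cC^k}=[\,c\,Q_k+L+\delta U\,]|_{\cC^k}
$$
for a unique constant $c$, where $L$ and $U$ are natural and $L$ is conformally invariant on all of $\cE^k$. On compact conformally flat manifolds, $\langle\xi,S\eta\rangle=c\langle\xi,Q_k\eta\rangle$ for closed $\xi$ and $\eta$.
\end{theorem}

\Pf The elements of $\cA^k$ that are linear in a $k$-form are its constant multiples. Theorem \ref{main} therefore gives the decomposition and the uniqueness of $c$, with an operator $L_0$ that is invariant on $\cC^k$. The formal adjoint $L_0^*$, applied to a free $k$-form, is globally invariant. There is no nonzero admissible element in that multidegree, so $L_0^*=L^*+\delta V$ with $L$ invariant on $\cE^k$. Thus $L_0=L+V^*d$, and $L_0$ agrees with $L$ on $\cC^k$.

On flat space $L$ annihilates closed forms. For $k\ge1$ this follows from (C) applied to $Ld$, and for $k=0$ it holds because $L1$ is a curvature polynomial of positive order. This proves the last statement. \Endpf

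In particular, on conformally flat manifolds any natural invariant pairing of this kind yields a constant multiple of the quadratic form $\Theta_k$ of \cite[Theorem 4.1]{BG2}.

\begin{corollary}\label{bidiff}
Suppose that the closed forms among the data have positive degree. Then every natural density with conformally invariant integral is a constant multiple of the Pfaffian, plus a local conformal invariant, plus a natural divergence. In particular, for $1\le k<n/2$ there is a natural conformally invariant bidifferential operator $B:\cC^k\times\cC^k\to\cE_0$ with
$$
\xi\cdot Q_k\eta=B(\xi,\eta)+\delta U(\xi,\eta).
$$
\end{corollary}

\Pf The admissible elements of $\cA^0$ are the constants. The Pfaffian is not trivial, since its integral over the round sphere is nonzero. (Triviality is a polynomial identity, so it does not depend on the signature.) Finally, $\sigma$ preserves multidegree, so it kills $\xi\cdot Q_k\eta$. \Endpf

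Thus the Q-like densities $Q_{\xi,\eta}$ of \cite[Proposition 5.1 and Theorem 5.2]{BG2} are trivial whenever $\xi$ and $\eta$ have positive degree. The same holds for the operators $Q^k_{\xi,\eta}$ on $\cC^\ell$, $\ell<k$, of \cite[Proposition 5.5]{BG2}, because $\cA^\ell$ is zero in their multidegree.

The linear Q-space of \cite{BG2} is defined by a linear change law. For its analogue on $k$-forms, the vanishing theorem determines which laws are possible.

\begin{proposition}
Let $1\le k<n/2$, and let $L:\cE^k\to\cE_k$ be a natural conformally invariant linear operator. There is a natural operator $S$ with
$$
\widehat Su=Su+L(\om u)\qquad\text{for all }u\in\cC^k
$$
if and only if $L$ annihilates $\cC^k$.
\end{proposition}

\Pf Necessity follows by taking $\om$ constant. If $L$ annihilates $\cC^k$, then $L(\om u)$ depends on $\om$ only through $d\om$, and so is a cocycle in $\cD^{k,1}$. Here $e=N=k$, so it equals $sS$ for some $S$, by Theorem \ref{vanishing}(i). Now integrate along $e^{2t\om}g$. \Endpf

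\section{An example}\label{example}
Let $n=4$ and $k=1$, and take as forms a free scalar function $f$ and a closed $1$-form $u$. The element $\chi=fu$ is admissible but not closed. We may take
$$
Q^{fu}=f\,Q_1u+\tfrac12(\delta df)\,u-\tfrac12\nd(df\cdot u).
$$
Indeed, under a conformal change the three terms acquire
$$
f\,\delta(d\om\wedge u),\qquad -(d\om\cdot df)\,u,\qquad (df\cdot u)\,d\om
$$
respectively, and these add up to $\delta(d\om\wedge fu)$. Hence $\sigma(Q^{fu})=fu$. By Theorem \ref{main}, $Q^{fu}$ cannot be written as $Q_1\chi'+L+\delta U$ with $\chi'\in\cA^1$ closed and $L$ conformally invariant.

The condition on the connection also appears when $k=1$. For an ordinary complex function $f$, the form $\operatorname{Im}(\bar f\,df)$ is admissible, and so has a Q-operator in every even dimension $n\ge4$. For a section $f$ of a Hermitian line bundle, $\operatorname{Im}(\bar f\,Df)$ depends on $D$, and so has none.

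\end{document}
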